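\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\D}{\mathbf D}
\newcommand{\LL}{\mathbf L}
\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\Tr}{Tr}
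\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Mass gap]{A mass gap for the $\Phi^4_3$ model at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equilibrium of the renormalised stochastic Allen--Cahn equation on $\R^3$, that is, the double-well $\Phi^4_3$ model, at a small noise intensity $\eps$. We prove that it is the equal mixture of two pure phases, each with exponentially decaying correlations and a mass gap. As $\eps\to0$, the mass converges to its classical value. A mass gap in the two-phase region has been known in two dimensions since the work of Glimm, Jaffe and Spencer in 1976.

The proof needs no cluster expansion. It starts from the principle of Hairer and Weber that counterterms leave no trace in small noise large deviations, whatever the ultraviolet cut-off. We sharpen this principle enough to compute periodic partition functions on a fixed torus up to a factor $1+o(1)$, and to show that antiperiodic ones are negligible. A doubling inequality turns this information on two tori into a spectral gap that is uniform in the volume and in the cut-off.
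\end{abstract}

\maketitle

\section{Introduction}

This article concerns the equilibrium states of the stochastic Allen--Cahn equation in three space dimensions when the noise is weak. We regularise the equation on a lattice of mesh $\delta$, where it reads
\begin{equation}\label{e:AC}
\partial_t u=\Delta u+\bigl(1+3\eps C^{(1)}_\delta-9\eps^2C^{(2)}_\delta\bigr)u-u^3+\sqrt{2\eps}\,\xi\;.
\end{equation}
Here $\xi$ is space-time white noise, and the diverging constants $C^{(i)}_\delta$ are those required for a non-trivial limit as $\delta\to0$. On a torus of side $L$ the invariant measure is
\begin{equation}\label{e:nu}
\nu_{\eps,\delta,L}(du)\propto\exp\Bigl(-\frac1\eps S(u)+\frac12\bigl(3C^{(1)}_\delta-9\eps C^{(2)}_\delta\bigr)\int u^2\Bigr)\,du\;,
\end{equation}
where $S$ is the classical action,
\[
S(u)=\int\Bigl(\frac12|\nabla u|^2+U(u)\Bigr)\;,\qquad U(u)=\frac14(u^2-1)^2\;.
\]
The limits of \eqref{e:nu} as $\delta\to0$ and $L\to\infty$ are the $\Phi^4_3$ measures of Euclidean field theory (see \cite{GJ,GH}), with $\eps$ playing the role of a temperature.

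For small $\eps$ one expects the field to choose one of the minima $\pm1$, and to fluctuate around it like a free field of mass $\sqrt{U''(1)}=\sqrt2$. Each of the two phases should then have a \emph{mass gap}: its Hamiltonian should have a unique ground state, separated from the rest of the spectrum, so that truncated correlations decay exponentially. In two dimensions, Glimm, Jaffe and Spencer proved the existence of the two phases in \cite{GJS75} and the mass gap in \cite{GJS76}, the latter by a convergent expansion around the minima.

In three dimensions, the mass gap at weak coupling in the \emph{one-phase} region goes back to \cite{FO,MS}, see also \cite{BFS}. Recent results on the infinite volume dynamics also concern high temperatures \cite{DHYZ} and now reach up to the critical point \cite{Erg}. Much less is known about the two-phase region. Fr\"ohlich, Simon and Spencer \cite{FSS} proved that it exists. Chandra, Gunaratnam and Weber \cite{CGW} extended the contour bounds of \cite{GJS75} to three dimensions and obtained surface order large deviations for the magnetisation. These results control the sign of the field, but not the decay of correlations within a phase. For the Ising model such decay holds at all non-critical temperatures \cite{DGR}, but this gives no bound that survives a continuum limit. To our knowledge, a mass gap has not been established anywhere in the two-phase region of $\Phi^4_3$.

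Our main result, Theorem~\ref{t:main}, establishes it for all sufficiently small $\eps$. Given $\mu<\sqrt2$ and $\eps$ small, every limit of \eqref{e:nu} along dyadic values of $\delta$ and $L$ has the form $\frac12(\nu^++\nu^-)$, and
\[
|\Cov_{\nu^\pm}(F_1,F_2)|\le e^{-\mu r}\sqrt{\Var_{\nu^\pm}F_1\,\Var_{\nu^\pm}F_2}
\]
for all square integrable observables separated by a coordinate slab of width $r$. The value $\sqrt2$ is optimal: the mass gap converges to it as $\eps\to0$. We deduce this from Theorem~\ref{t:lattice}, which says that the lattice Hamiltonian has two almost degenerate ground states with a gap at least $\mu$ above them, uniformly in $\delta$ and $L$.

Our starting point is an idea of Hairer and Weber \cite{HW}. They describe the renormalised equation by finitely many random variables in a fixed Wiener chaos. When the noise is scaled by $\sqrt\eps$ and shifted in a Cameron--Martin direction, only the part of each variable built entirely from the shift survives. The counterterms act on the other parts, so the rate function is the classical one for \emph{every} relation between $\eps$ and $\delta$. Their theorem concerns the dynamics and has logarithmic precision, so we cannot apply it directly. We prove instead a static and quantitative form of the same principle, Proposition~\ref{p:shift}: on shifts of the free field, the renormalised action equals the classical action up to a small \emph{relative} error. This yields both a large deviation bound for interfaces and Gaussian asymptotics at the minima.

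The proof of Proposition~\ref{p:shift} uses the variational method and the change of drift of Barashkov and Gubinelli \cite{BG}. There are several related results in a fixed volume. Aida \cite{Aida} used large deviations in Wiener chaos for the semiclassical limit of spatially cut-off $P(\phi)_2$ Hamiltonians. Klose and Mayorcas \cite{KM} derived large deviations for the $\Phi^4_3$ measure on a torus from those of the dynamics. Barashkov and Laarne \cite{BL} obtained Gaussian asymptotics for double-well partition functions in three dimensions. We need a version on the lattice, with antiperiodic boundary conditions allowed, and with the same vacuum energy per unit volume on all tori.

The passage to infinite volume rests on the fact that a partition function is the trace of a positive operator in each of the three directions. This is Nelson's symmetry, applied to the vacuum energy by Guerra \cite{Gue}. We show that it forces a certain entropy to be essentially squared whenever the torus is doubled. The outcome is a finite-size criterion for a gap, in the spirit of \cite{Kna}, and a kind of converse to the finite-size asymptotics derived from contour expansions in \cite{BI}. The inequality is elementary and we claim no priority for it. By itself it only detects a unique ground state. To apply it to two phases, we sum over periodic and antiperiodic boundary conditions, a device familiar from gauge theory \cite{tH}.

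\subsection{Structure of the article}
Section~\ref{s:torus} treats a fixed torus and contains all of the ultraviolet analysis. Section~\ref{s:doubling} proves the finite-size criterion in an abstract setting. The two are combined in Section~\ref{s:gap}, where the main results are stated and proved.

\section{Small noise asymptotics on a fixed torus}\label{s:torus}

\subsection{Partition functions}
Let $\D=\{1,2,4,\dots\}$. We always assume that $1/\delta\in\D$, $\delta\le\frac14$ and $\eps\le1$, and that side lengths belong to $\D$. Let $\LL=\delta\Z^3$. Integrals over subsets of $\LL$ are sums weighted by $\delta^3$, $\nabla$ is the forward difference gradient and $\Delta$ the nearest neighbour Laplacian. We put $A=2-\Delta$, write $G$ for the convolution kernel of $A^{-1}$ on $\LL$, and set
\begin{equation}\label{e:const}
C^{(1)}_\delta=G(0)\;,\qquad C^{(2)}_\delta=\frac23\int_\LL G^3\;.
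\end{equation}

\begin{remark}
These are the usual tadpole and sunset constants. All proofs remain valid if they are changed by bounded amounts, as long as they do not depend on the torus.
\end{remark}

Fix $\ell_1,\ell_2,\ell_3\in\D$, and let $\Lambda=\LL\cap\prod_i[-\ell_i/2,\ell_i/2)$ and $|\Lambda|=\ell_1\ell_2\ell_3$. For $\theta\in\{\pm\}^3$ let $\cH_\theta$ be the space of functions $\phi\colon\LL\to\R$ with $\phi(x+\ell_ie_i)=\theta_i\phi(x)$, with scalar product $\scal{f,g}=\int_\Lambda fg$. We write $\theta=+$ for the periodic case and $\bar\phi$ for the average over $\Lambda$. In the variable $\phi=u/\sqrt\eps$, the action and the partition functions are
\[
\cA(\phi)=\frac1\eps S(\sqrt\eps\phi)-\frac12\bigl(3\eps C^{(1)}_\delta-9\eps^2C^{(2)}_\delta\bigr)\int_\Lambda\phi^2\;,\qquad
\cZ_\theta=\int_{\cH_\theta}e^{-\cA(\phi)}\,d\phi\;,
\]
with $d\phi=\prod_{x\in\Lambda}d\phi(x)$. Let $\cZ^{\rm free}_\theta$ be defined in the same way with $\frac12\scal{\phi,A\phi}$ in place of $\cA$. We have
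\begin{equation}\label{e:griffiths}
\cZ_\theta\le\cZ_+\;,\qquad\cZ^{\rm free}_\theta\le\cZ^{\rm free}_+\;.
\end{equation}
Indeed, expand the nearest neighbour couplings into power series. Since the single site weights are even, all terms are non-negative for $\theta=+$, and changing $\theta$ only changes some of their signs.

In this section, $C$ and the constants in $\lesssim$ and $O(\cdot)$ may depend on $\ell_1,\ell_2,\ell_3$ and on the number $R$ below, but never on $\eps$ or $\delta$.

\begin{theorem}\label{t:torus}
There are numbers $\fe=\fe(\eps,\delta)$, independent of $\Lambda$ and $\theta$, with the following property. Put $\cN=\cZ^{\rm free}_+e^{\fe|\Lambda|}$ and let $R\ge1$. If $\eps$ is small enough, depending only on $\ell_1,\ell_2,\ell_3$ and $R$, then for all $\delta$:
\begin{enumerate}
\item For $\theta\ne+$ one has $\min_{\cH_\theta}S\ge1/C$ and
\[
\cZ_\theta\le\cN\exp\Bigl(-\frac{1-C\eps^{1/6}}{\eps}\min_{\cH_\theta}S\Bigr)\;.
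\]
\item For $f\in\cH_+$ with $\sup|f|\le R$,
\[
\int_{\cH_+}\mathbf 1_{\bar\phi>0}\,e^{\scal{f,\phi-\eps^{-1/2}}-\cA(\phi)}\,d\phi=\cN\exp\Bigl(\frac12\scal{f,A^{-1}f}+O(\eps^{1/6})\Bigr)\;.
\]
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{Decomposition into scales}
Fix a smooth non-increasing function $\rho$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $1\le t\le T:=4/\delta$ let
\[
\rho_t=\rho(A/t^2)\;,\quad G_t=\rho_tA^{-1}\;,\quad\dot G_t=-2t^{-3}\rho'(A/t^2)\;,\quad J_t=\dot G_t^{1/2}\;.
\]
The spectrum of $A$ lies in $[2,T^2]$, so $G_1=0$ and $G_T=A^{-1}$. We use the same letters for these operators and for their kernels on $\LL$. The symbols of $\rho_t$ and $t^3\dot G_t$ are smooth functions on the dual torus, supported in $|k|\lesssim t$. Their derivatives of order $j$ are $O(t^{-j})$ because $\delta t\le4$. Integration by parts therefore gives
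\begin{equation}\label{e:kernel}
t^{-3}|\rho_t(y)|+|\dot G_t(y)|+t^{-1}|\nabla\dot G_t(y)|\lesssim(1+t|y|)^{-10}\;.
\end{equation}
In particular $\rho_t$ and $t^3\dot G_t$ are bounded on $L^q$, uniformly in $t$ and $q$, and
\begin{equation}\label{e:L1}
\int_\LL|\dot G_t(y)|(1+t|y|)\,dy\lesssim t^{-3}\;.
\end{equation}
Write $\tau_yf=f(\cdot+y)$. On the range of $J_t$ we have $t^2\le A\le2t^2$, so for $f$ in this range
\begin{equation}\label{e:bern}
\|\tau_yf-f\|_{L^2}\lesssim\min(1,t|y|)\,\|f\|_{L^2}\;.
\end{equation}

Let $B$ be a standard Brownian motion in $\cH_\theta$ and $W_t=\int_1^tJ_s\,dB_s$. Then $W_T$ is the free field with covariance $A^{-1}$, and
\[
\E\,W_s(x)W_t(x+y)=Q_{s\wedge t}(y)\;,\qquad Q_t(y)=\sum_{n\in\Z^3}\theta^n\,G_t(y+n\ell)\;,
\]
where $\theta^n=\prod\theta_i^{n_i}$ and $n\ell=(n_i\ell_i)_i$. Integrating \eqref{e:kernel} gives $|G_t(y)|\lesssim\min(t,|y|^{-1})(1+|y|)^{-9}$. Hence, with $d(y)$ the distance from $y$ to the periods $n\ell$,
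\begin{equation}\label{e:Q}
|Q_t(y)|\lesssim\min\bigl(t,d(y)^{-1}\bigr)\;,\qquad|Q_t(y)-G_t(y)|\lesssim1+t|y|\;.
\end{equation}
For the second bound, note that $|y+n\ell|\ge\frac12$ if $y\in\Lambda$ and $n\ne0$, while $|y|\ge\frac12$ if $y\notin\Lambda$. In the same way, the gradient bound in \eqref{e:kernel} shows that
\begin{equation}\label{e:Qlip}
Q_T(y)-G(y)=Q_T(0)-G(0)+O(|y|)\;,\qquad y\in\Lambda\;.
\end{equation}

\subsection{Bounds in Wiener chaos}
For a random function $f$ which is periodic or belongs to $\cH_\theta$, we use norms that include the expectation:
\[
\|f\|_q=\Bigl(\E\int_\Lambda|f|^q\Bigr)^{1/q}\;,\qquad[f]_{q,\sigma}=\|f\|_q+\sup_{y\in\LL\setminus\{0\}}|y|^{-\sigma}\|\tau_yf-f\|_q\;.
\]
The Wick powers $W^{(n)}_t=\wick{W_t^n}$ are martingales in $t$. Recall that on the $n$-th Wiener chaos the $L^q$ norm is at most $(q-1)^{n/2}$ times the $L^2$ norm, for $q\ge2$. Thus
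\begin{equation}\label{e:hyper}
\|W^{(n)}_t\|_q\lesssim(qt)^{n/2}\;,\qquad q\ge2,\quad n\le5\;.
\end{equation}
The next lemma improves on this bound when a Wick monomial is tested against a regular function. No independence between the two is assumed.

\begin{lemma}\label{l:chaos}
Let $2\le n\le5$, $t_1,\dots,t_n\le t\le T$, $y_1,\dots,y_n\in\LL$ and $\Xi=\wick{\prod_k\tau_{y_k}W_{t_k}}$. Let $f$ be a random function with the same periodicity as $\Xi$. For fixed $q\in(1,2]$ and $\sigma\in(0,1)$ one has, uniformly in the $t_k$ and $y_k$,
\[
|\E\scal{\Xi,f}|\lesssim t^{n/2-\sigma}[f]_{q,\sigma}\;.
\]
\end{lemma}

\begin{proof}
For dyadic $r\in[\delta,1]$ let $P_r$ be the average of $\tau_y$ over $y\in[0,r)^3\cap\LL$, and let $\tilde P_r$ be its average over $y\in\{0,r\}^3$. Then $P_{2r}=P_r\tilde P_r$. Choose a dyadic $r_0\in[\delta,1]$ comparable to $1/t$ and write
\[
f=(1-P_{r_0})f+\sum_{r_0\le r<1}P_r(1-\tilde P_r)f+P_1f\;.
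\]
The covariance of $\Xi$ is a sum of products of $n$ translated kernels $Q_s$ with $s\le t$. We bound $n-2$ of them by $Ct$. By \eqref{e:Q}, the average of $Q_s^2$ over any cube of side $r$ is $O(r^{-2})$. By Cauchy--Schwarz, $P_r^*\Xi(x)$ therefore has variance $O(t^{n-2}r^{-2})$. If $q'$ is the conjugate exponent, we get $\|P_r^*\Xi\|_{q'}\lesssim t^{n/2}(tr)^{-1}$, as well as $\|\Xi\|_{q'}\lesssim t^{n/2}$. H\"older's inequality now gives
\[
|\E\scal{\Xi,f}|\lesssim t^{n/2}\Bigl(r_0^\sigma+\sum_{r_0\le r\le1}(tr)^{-1}r^\sigma\Bigr)[f]_{q,\sigma}\;,
\]
and the bracket is $O(t^{-\sigma})$.
\end{proof}

\subsection{The renormalised action on shifts}
Set $\beta=1$ if $\theta=+$ and $\beta=0$ otherwise. We expand around the constant $\phi_*=\beta\eps^{-1/2}\in\cH_\theta$ and put
\[
V(X)=\cA(\phi_*+X)-\tfrac12\scal{X,AX}\;,\qquad\text{so that}\qquad\cZ_\theta=\cZ^{\rm free}_\theta\,\E e^{-V(W_T)}\;.
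\]
A \emph{drift} is a progressively measurable process $v$ in $\cH_\theta$ with $\int_1^T\|v_t\|_2^2\,dt<\infty$. It produces the shift $D_t=\int_1^tJ_sv_s\,ds$. We write $Z_t=\phi_*+D_t$ and remove the singular part of the drift by setting
\begin{equation}\label{e:l}
l_t=v_t+\eps J_t\bigl(W^{(3)}_t+3W^{(2)}_tZ_t\bigr)\;,\qquad h=\int_1^TJ_tl_t\,dt\;.
\end{equation}
Accordingly $D_t=\eps Y_t+K_t$, where $Y_1=K_1=0$ and
\[
\dot Y_t=-\dot G_tW^{(3)}_t\;,\qquad\dot K_t=J_tl_t-3\eps\dot G_t\bigl(W^{(2)}_tZ_t\bigr)\;.
\]
We fix the exponent $p=15/4$. By \eqref{e:L1}, \eqref{e:hyper} and H\"older's inequality, for each fixed $q$,
\begin{equation}\label{e:dots}
\|\dot Y_t\|_q\lesssim t^{-3/2}\;,\qquad\|\dot K_t\|_2\lesssim t^{-3/2}\|l_t\|_2+\eps t^{-2}\|Z_t\|_p\;.
\end{equation}
Since $\int_1^TJ_t^2\,dt=A^{-1}$, Cauchy--Schwarz gives $\scal{h,Ah}\le\int_1^T\scal{l_t,l_t}\,dt$. Hence
\[
\cX:=\frac12\int_1^T\|l_t\|_2^2\,dt-\frac12\E\scal{h,Ah}\ge0\;.
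\]
Finally, let $u=\sqrt\eps Z_T$ be the rescaled shift and $g=\beta+\sqrt\eps h$ its regular part.

\begin{proposition}\label{p:shift}
There are numbers $\fe(\eps,\delta)$, independent of $\Lambda$ and $\theta$, such that the following holds. Let $v$ be a drift with $\|D_T\|_4<\infty$, and let $\cE\ge1$ be a number with
\begin{equation}\label{e:hyp}
\int_1^T\|l_t\|_2^2\,dt\le\cE\;,\qquad\sup_t\|D_t\|_p\le(\cE/\eps)^{1/4}\;.
\end{equation}
Then $\|h\|_2\lesssim\cE^{1/2}$, $\|D_T-h\|_2\lesssim\eps^{1/2}\cE^{1/4}$, and
\begin{multline}\label{e:shift}
\E V(W_T+D_T)+\frac12\int_1^T\|v_t\|_2^2\,dt
=-\fe|\Lambda|+\cX+\frac1\eps\E\int_\Lambda\Bigl(\frac12|\nabla g|^2+U(u)\Bigr)\\
+O\bigl(\eps^{1/6}\cE+(1-\beta)\cE^{1/2}\bigr)\;.
\end{multline}
\end{proposition}

\begin{proof}
We omit the index $t$ when it equals $T$.

\emph{Step 1: regularity of the shift.} We have $\|Z_t\|_p\lesssim\eps^{-1/2}\cE^{1/4}$. The bound on $h$ follows from $\cX\ge0$, and the bound on $D-h=\eps Y-3\eps\int\dot G_t(W^{(2)}_tZ_t)\,dt$ follows as in \eqref{e:dots}. For fixed $\sigma\in[0,1)$, \eqref{e:dots} and Cauchy--Schwarz give
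\begin{equation}\label{e:K}
\int_t^Ts^\sigma\|\dot K_s\|_2\,ds\lesssim t^{\sigma-1}\cE^{1/2}\;.
\end{equation}
Together with \eqref{e:bern} and $\int_1^\infty\min(1,s|y|)s^{-3/2}ds\lesssim|y|^{1/2}$, this yields
\begin{equation}\label{e:reg}
[K_t]_{2,3/4}+[D_t]_{2,1/2}+t^{1/2}\|D-D_t\|_2\lesssim\cE^{1/2}\;.
\end{equation}
Each of the functions $f=\phi_*$, $\tau_yD_t$, $\tau_yZ_t$ thus satisfies $\|f\|_3+[f]_{2,1/2}\lesssim(\cE/\eps)^{1/2}$. For any two of them, H\"older's inequality gives
\begin{equation}\label{e:prod}
[f_1f_2]_{6/5,1/2}\lesssim\cE/\eps\;.
\end{equation}
Since $W$ is a martingale and different chaoses are orthogonal, \eqref{e:K} also gives
\begin{equation}\label{e:WD}
\bigl|\E\scal{W,D}-\E\scal{W_t,D_t}\bigr|=\Bigl|\int_t^T\E\scal{W_s,\dot K_s}\,ds\Bigr|\lesssim t^{-1/2}\cE^{1/2}\;.
\end{equation}
Consequently the quantity $n_t=\E\int_\Lambda(2W_tZ_t+Z_t^2)$ satisfies
\begin{equation}\label{e:n}
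|n_T-n_t|\lesssim t^{-1/2}\eps^{-1/2}\cE\;.
\end{equation}

\emph{Step 2: expansion.} Put $\varsigma=Q(0)-C^{(1)}_\delta$, which is $O(1)$ by \eqref{e:Q}. For $\phi=W+Z$ we have $\E\int_\Lambda\phi^2=Q(0)|\Lambda|+n_T$ and
\[
\phi^4-6Q(0)\phi^2+3Q(0)^2=W^{(4)}+4W^{(3)}Z+6W^{(2)}Z^2+4WZ^3+Z^4\;.
\]
Write $Z$ and $Z^2$ as integrals of their $t$-derivatives. The martingale property then gives
\[
\E\int_\Lambda\Bigl(W^{(3)}Z+\frac32W^{(2)}Z^2\Bigr)=\int_1^T\E\bigl\langle J_t(W^{(3)}_t+3W^{(2)}_tZ_t),v_t\bigr\rangle\,dt\;,
\]
all terms being integrable because $p>2$. We complete the square using \eqref{e:l}. The left hand side of \eqref{e:shift} becomes
\begin{multline}\label{e:expand}
\frac12\int_1^T\|l_t\|_2^2\,dt-\|D\|_2^2+\frac1\eps\E\int_\Lambda U(u)\\
-\Bigl(\frac32C^{(1)}_\delta+\frac34\eps\bigl(C^{(1)}_\delta\bigr)^2\Bigr)|\Lambda|+R_1+R_2+R_3\;,
\end{multline}
where
\begin{align*}
R_1&=\tfrac34\eps\varsigma^2|\Lambda|+\tfrac32\varsigma\bigl(\eps n_T-|\Lambda|\bigr)-3(1-\beta)\E\scal{W,D}\;,\\
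R_2&=\eps\,\E\scal{W,3\phi_*D^2+D^3}\;,\\
R_3&=\tfrac92\eps^2C^{(2)}_\delta\bigl(Q(0)|\Lambda|+n_T\bigr)-\frac{\eps^2}2\int_1^T\bigl\|J_t(W^{(3)}_t+3W^{(2)}_tZ_t)\bigr\|_2^2\,dt\;.
\end{align*}
Replacing $\|D\|_2^2$ by $\|h\|_2^2$ costs $O(\eps^{1/2}\cE)$. The first line of \eqref{e:expand} then equals $\cX+\eps^{-1}\E\int(\frac12|\nabla g|^2+U(u))$. Moreover $\eps n_T=\beta|\Lambda|+O(\eps^{1/2}\cE)$, so \eqref{e:WD} with $t=1$ gives $R_1=O(\eps^{1/2}\cE+(1-\beta)\cE^{1/2})$.

\emph{Step 3: the term $R_2$.} We telescope over $t\in\D$, $t<T$. By the martingale property,
\[
R_2=\eps\sum_t\E\bigl\langle W_{2t}(D_{2t}-D_t),\Pi_t\bigr\rangle\;,
\]
where $\Pi_t=3\phi_*(D_t+D_{2t})+D_t^2+D_tD_{2t}+D_{2t}^2$. We split $D_{2t}-D_t$ into the increments of $\eps Y$ and of $K$.

For $s\in[t,2t]$ we have $W_{2t}\,\tau_yW^{(3)}_s=\wick{W_{2t}(\tau_yW_s)^3}+3Q_s(y)\,\tau_yW^{(2)}_s$. By Lemma~\ref{l:chaos} and \eqref{e:prod}, its expected pairing with $\Pi_t$ is $O(t^{3/2}\cE/\eps)$. Integrating against $\dot G_s(y)\,dy\,ds$ shows that the increment of $\eps Y$ contributes $O(\eps t^{-1/2}\cE)$ to $R_2$.

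For the increment of $K$, we have by \eqref{e:K} and \eqref{e:hyp}
\[
\|K_{2t}-K_t\|_2\lesssim t^{-1}\cE^{1/2},\quad\|K_{2t}-K_t\|_p\lesssim(\cE/\eps)^{1/4},\quad\|\Pi_t\|_{p/2}\lesssim\eps^{-3/4}\cE^{1/2}.
\]
Since $\frac2{45}+\frac13+\frac1{3p}+\frac2p=1$, H\"older's inequality bounds its contribution by
\[
\eps\,\|W_{2t}\|_{45/2}\,\|K_{2t}-K_t\|_2^{2/3}\,\|K_{2t}-K_t\|_p^{1/3}\,\|\Pi_t\|_{p/2}\lesssim\eps^{1/6}t^{-1/6}\cE^{11/12}\;.
\]
Summing over $t$ gives $R_2=O(\eps^{1/6}\cE)$.

\emph{Step 4: cancellation of the mass counterterm.} Let $\gamma_t=2\int_\LL\dot G_tG_t^2$. Then $|\gamma_t|\lesssim t^{-1}$ and $\int_1^T\gamma_t\,dt=C^{(2)}_\delta$. By \eqref{e:n},
\[
R_3=\eps^2\bigl(I_0-3I_1-\tfrac92I_2\bigr)+O(\eps\cE)\;,
\]
where
\begin{align*}
I_0&=\frac92C^{(2)}_\delta Q(0)|\Lambda|-\frac12\int_1^T\E\scal{W^{(3)}_t,\dot G_tW^{(3)}_t}\,dt\;,\\
I_1&=\int_1^T\E\Bigl(\scal{W^{(2)}_tZ_t,\dot G_tW^{(3)}_t}-3\gamma_t\scal{W_t,Z_t}\Bigr)\,dt\;,\\
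I_2&=\int_1^T\E\Bigl(\scal{W^{(2)}_tZ_t,\dot G_t(W^{(2)}_tZ_t)}-\gamma_t\scal{Z_t,Z_t}\Bigr)\,dt\;.
\end{align*}
We write $\dot G_t=\int_\LL\dot G_t(y)\tau_y\,dy$ and use Wick's formula,
\begin{align*}
W^{(2)}_t\tau_yW^{(2)}_t&=\wick{W_t^2(\tau_yW_t)^2}+4Q_t(y)\wick{W_t\tau_yW_t}+2Q_t(y)^2\;,\\
W^{(2)}_t\tau_yW^{(3)}_t&=\wick{W_t^2(\tau_yW_t)^3}+6Q_t(y)\wick{W_t(\tau_yW_t)^2}+6Q_t(y)^2\tau_yW_t\;.
\end{align*}
Note that $|Q_t(y)^2-G_t(y)^2|\lesssim t(1+t|y|)$ by \eqref{e:Q}.

In $I_2$, the two Wick monomials are paired with $Z_t\tau_yZ_t$. By Lemma~\ref{l:chaos}, \eqref{e:prod} and \eqref{e:L1}, they contribute $O(t^{-3/2}\cE/\eps)$ to the integrand. What remains is
\[
2\int_\LL\dot G_t(y)\Bigl(Q_t(y)^2\,\E\scal{Z_t,\tau_yZ_t-Z_t}+\bigl(Q_t(y)^2-G_t(y)^2\bigr)\|Z_t\|_2^2\Bigr)\,dy\;,
\]
which obeys the same bound by \eqref{e:reg}. Hence $I_2=O(\cE/\eps)$.

The term $I_1$ is linear in $Z_t=\phi_*+\eps Y_t+K_t$. The constant $\phi_*$ contributes nothing, by parity. Consider $K_t$. By Lemma~\ref{l:chaos} with $(q,\sigma)=(2,\frac34)$, the two Wick monomials contribute $O(t^{-5/4}\cE^{1/2})$ to the integrand. What remains is
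\[
6\int_\LL\dot G_t(y)\Bigl(Q_t(y)^2\,\E\scal{W_t,\tau_{-y}K_t-K_t}+\bigl(Q_t(y)^2-G_t(y)^2\bigr)\E\scal{W_t,K_t}\Bigr)\,dy\;,
\]
which again obeys the same bound by \eqref{e:reg}. Since $\E\scal{W_t,Y_t}=0$, we obtain
\[
I_1=\eps\int_1^T\E\scal{W^{(2)}_tY_t,\dot G_tW^{(3)}_t}\,dt+O(\cE^{1/2})\;.
\]

\emph{Step 5: the vacuum energy.} Two diverging constants are left. We show that, up to $O(1)$, each is $|\Lambda|$ times a number depending only on $\delta$. The last integral equals
\[
-36|\Lambda|\int_{1\le s\le t\le T}\int_{\LL^2}\dot G_t(y)\dot G_s(z)\,Q_t(y)Q_s(z)Q_s(y-z)^2\,dy\,dz\,ds\,dt\;.
\]
By \eqref{e:Q}, replacing each $Q$ by $G$ changes the product of these four kernels by $O(ts^2(1+t|y|+s|z|))$. By \eqref{e:L1} the integral changes by $O(\int_{s\le t}t^{-2}s^{-1}\,ds\,dt)=O(1)$, and the new integral does not depend on $\Lambda$ or $\theta$.

For $I_0$, we use
\[
\frac12\int_1^T\E\scal{W^{(3)}_t,\dot G_tW^{(3)}_t}\,dt=3|\Lambda|\int_1^T\!\!\int_\Lambda\dot Q_tQ_t^3\,dt=\frac34|\Lambda|\int_\Lambda Q^4\;.
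\]
By \eqref{e:Qlip}, $Q^4=G^4+4(Q(0)-G(0))G^3+O((\delta+|y|)^{-2})$ on $\Lambda$. The integrals of $G^3$ and $G^4$ outside $\Lambda$ are bounded. In view of \eqref{e:const}, the terms containing $Q(0)$ cancel and
\[
I_0=|\Lambda|\Bigl(3G(0)\int_\LL G^3-\frac34\int_\LL G^4\Bigr)+O(1)\;.
\]
We define $-\fe$ as the sum of the coefficients of $|\Lambda|$ found here and in \eqref{e:expand}, with their prefactors, and \eqref{e:shift} follows.
\end{proof}

\subsection{The variational formula}
We use the formula of Bou\'e and Dupuis \cite{BD} together with F\"ollmer's description of the optimiser, see \cite{Leh}. Let $\Psi\colon\cH_\theta\to\R$ be continuous, bounded from below and of polynomial growth. Then every drift satisfies
\begin{equation}\label{e:BD}
-\log\E e^{-\Psi(W_T)}\le\E\Psi(W_T+D_T)+\frac12\int_1^T\|v_t\|_2^2\,dt\;.
\end{equation}
Moreover, on a suitable filtered probability space there is an \emph{optimal} drift. For it, equality holds, and the law of the path $(W_t+D_t)_t$ is the law of $(W_t)_t$ reweighted by a multiple of $e^{-\Psi(W_T)}$.

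The quartic term of the action only controls the shift at the final scale $T$. For the optimal drift this is enough to verify \eqref{e:hyp}.

\begin{lemma}\label{l:optimal}
For the optimal drift, $\cE_0=1+\int_1^T\|l_t\|_2^2\,dt+\eps\|D_T\|_4^4$ is finite, and \eqref{e:hyp} holds with $\cE=C\cE_0$. The constant does not depend on $\Psi$.
\end{lemma}

\begin{proof}
The Gaussian field $W_t-\rho_tW_T$ has covariance $(1-\rho_t)G_t$ and is independent of $W_T$. The reweighting therefore does not change its law. Thus $\zeta_t=D_t-\rho_tD_T$ is the difference of two fields with this law, and $\|\zeta_t\|_{30}\lesssim t^{1/2}$. Since $W_T+D_T$ has all moments, both $N=\sup_t\|D_t\|_p$ and $\cE_0$ are finite.

On the other hand, $\zeta_t=\int_1^T(\mathbf 1_{s\le t}-\rho_t)\dot D_s\,ds$. The integrand vanishes unless $t/2\le s\le2t$, because $\dot D_s$ lies in the range of $J_s$. By \eqref{e:dots} we get $\|\zeta_t\|_2\lesssim t^{-1/2}(\cE_0^{1/2}+N)$. The powers of $t$ cancel in the interpolation
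\[
\|\zeta_t\|_p\le\|\zeta_t\|_2^{1/2}\|\zeta_t\|_{30}^{1/2}\lesssim\cE_0^{1/4}+N^{1/2}\;.
\]
As $\|\rho_tD_T\|_p\lesssim(\cE_0/\eps)^{1/4}$, we conclude that $N\lesssim(\cE_0/\eps)^{1/4}+N^{1/2}$, which implies the claim.
\end{proof}

For the opposite bound we need a drift with a prescribed $l$.

\begin{lemma}\label{l:trial}
Let $\theta=+$ and $\sup|f|\le R$. For small $\eps$ there is a drift with $l_t=J_tf$ and $\sup_t\|D_t\|_4\lesssim1$.
\end{lemma}

\begin{proof}
We solve the linear equation
\[
D_t=D^0_t-3\eps\int_1^t\dot G_s\bigl(W^{(2)}_sD_s\bigr)\,ds\;,\quad D^0_t=G_tf+\eps Y_t-3\eps\phi_*\int_1^t\dot G_sW^{(2)}_s\,ds
\]
by iteration, and then define $v$ by \eqref{e:l}. We have $\|D^0_t\|_8\lesssim1$. In the $n$-th term of the series, we estimate each of the $n$ factors $W^{(2)}_s$ by $\|W^{(2)}_s\|_{8n}\lesssim ns$. The integration variables are ordered, so this term is bounded in $\|\cdot\|_4$ by
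\[
\frac{(C\eps n)^n}{n!}\Bigl(\int_1^\infty s^{-2}\,ds\Bigr)^n\le(eC\eps)^n\;.
\]
This is summable for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:torus}]
Let $\psi(x)=\frac12(1-x^2)$ for $|x|\le1$ and $\psi(x)=|x|-1$ otherwise. This function is $1$-Lipschitz, $\psi^2\le U$ with equality on $[-1,1]$, and
\begin{equation}\label{e:psi}
\psi(1+x)^2\ge x^2-|x|^3\;,\qquad(x-\beta)^4\lesssim(U-\psi^2)(x)+(x-\beta)^2\;.
\end{equation}
Put $\tilde S(g)=\int_\Lambda(\frac12|\nabla g|^2+\psi(g)^2)$. For an optimal drift, let $\cE=C\cE_0$ and
\[
\cR=\cX+\frac1\eps\E\int_\Lambda(U-\psi^2)(u)\ge0\;.
\]
We have $\|u-g\|_2\lesssim\eps\cE^{1/4}$ and $\|\psi(u)\|_2+\|\psi(g)\|_2\lesssim1-\beta+(\eps\cE)^{1/2}$. Hence we may replace $\psi(u)^2$ by $\psi(g)^2$, and the right hand side of \eqref{e:shift} equals
\begin{equation}\label{e:reduced}
-\fe|\Lambda|+\cR+\eps^{-1}\E\tilde S(g)+O\bigl(\eps^{1/6}\cE+(1-\beta)\cE^{1/2}\bigr)\;.
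\end{equation}
By \eqref{e:psi}, $\eps\|D_T\|_4^4\lesssim\cR+\|D_T\|_2^2\lesssim\cR+\|h\|_2^2+\cE^{1/2}$. It follows that
\begin{equation}\label{e:close}
\cE\lesssim1+\cR+\E\scal{h,Ah}\;.
\end{equation}

\emph{Antiperiodic conditions.} Let $\theta\ne+$ and $\Psi=V$. On $\cH_\theta$ we have the Poincar\'e inequality $\int g^2\lesssim\int|\nabla g|^2$. Since $1\lesssim\psi(x)+|x|$, this gives $\tilde S(g)\gtrsim1+\scal{g,Ag}$. Thus $\Sigma=\cR+\eps^{-1}\E\tilde S(g)$ satisfies $\Sigma\gtrsim\eps^{-1}$ and, by \eqref{e:close}, $\Sigma\gtrsim\cE$. The error in \eqref{e:reduced} is therefore $O(\eps^{1/6}\Sigma)$. Truncating $g$ to $[-1,1]$ increases neither $S$ nor $\tilde S$, so the two have the same minimum. Together with \eqref{e:griffiths}, this proves the first claim.

\emph{Periodic conditions, upper bound.} Let $\theta=+$. To exclude the well at $-1$ we take
\[
\Psi(X)=V(X)-\scal{f,X}+(\phi_*+\bar X)_-^2\;,
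\]
where $x_\pm=\max(\pm x,0)$. We claim that
\begin{equation}\label{e:penal}
\log\E e^{-\Psi(W_T)}=\fe|\Lambda|+\tfrac12\scal{f,A^{-1}f}+O(\eps^{1/6})\;.
\end{equation}
Take the optimal drift and $X=W_T+D_T$. Then $\E\scal{f,X}=\E\scal{f,h}+O(\eps^{1/2}\cE)$. We apply $x_-^2\le2(x+y)_-^2+2y_+^2$ with $x=\frac32\phi_*+\bar h$ and $x+y=\phi_*+\bar X$. Since $\bar W_T$ is Gaussian with bounded variance, $\E(\bar W_T-\phi_*/2)_+^2\lesssim\eps$, and we get
\[
\E(\phi_*+\bar X)_-^2\ge\frac1{2\eps}\E\bigl(\bar g+\tfrac12\bigr)_-^2-O(\eps\cE)\;.
\]
Let $\Phi(h)=\eps^{-1}\bigl(\tilde S(g)+\frac12(\bar g+\frac12)_-^2\bigr)$. We have $|\bar g-1|\lesssim\psi(\bar g)+(\bar g+\frac12)_-$ and $\psi(\bar g)\le\psi(g)+|g-\bar g|$. With the Poincar\'e inequality for $g-\bar g$, this gives $\Phi(h)\gtrsim\scal{h,Ah}$. By \eqref{e:reduced} and \eqref{e:close}, for small $\eps$,
\[
-\log\E e^{-\Psi(W_T)}+\fe|\Lambda|\ge\inf_{h\in\cH_+}\Bigl((1-C\eps^{1/6})\Phi(h)-\scal{f,h}\Bigr)-C\eps^{1/6}\;.
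\]
The expression in the infimum is positive unless $\scal{h,Ah}\lesssim1$. In that case $\int|h|^3\lesssim1$ by the discrete Sobolev inequality, so $\Phi(h)\ge\frac12\scal{h,Ah}-C\eps^{1/2}$ by \eqref{e:psi}. The infimum is thus at least $-\frac12\scal{f,A^{-1}f}-C\eps^{1/6}$. This is the upper bound in \eqref{e:penal}.

\emph{Periodic conditions, lower bound.} We insert the drift of Lemma~\ref{l:trial} into \eqref{e:BD}. For it, $h=A^{-1}f$, $\cX=0$, and \eqref{e:hyp} holds with $\cE=O(1)$. Moreover
\[
\frac1\eps\E\int_\Lambda U(u)=\E\int_\Lambda\Bigl(D_T^2+\sqrt\eps D_T^3+\frac\eps4D_T^4\Bigr)=\scal{h,h}+O(\eps^{1/2})\;,
\]
and $\E(\phi_*+\bar X)_-^2\le\eps\E\bar X^4\lesssim\eps$. Proposition~\ref{p:shift} now gives the lower bound in \eqref{e:penal}.

It remains to remove the penalty. Let $\mathcal I(f)$ be the integral in the second claim. By the symmetry $\phi\mapsto-\phi$,
\[
\cZ^{\rm free}_+\,\E e^{-\Psi(W_T)}=\mathcal I(f)+\int\mathbf 1_{\bar\phi>0}\,e^{-\bar\phi^2-\scal{f,\phi+\phi_*}-\cA(\phi)}\,d\phi\;.
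\]
In particular $\mathcal I(f)\lesssim\cN$. Use $-\bar\phi^2\le s^2-2s\bar\phi$ with $s=1+|\int_\Lambda f|$. The last term is then at most $e^{s^2-2\phi_*}\mathcal I(-f-2s/|\Lambda|)$. This is $O(e^{-2/\sqrt\eps}\cN)$ by the bound just obtained, applied with a larger $R$.
\end{proof}

\section{Spectral gaps from partition functions}\label{s:doubling}

In this section $\cZ\colon\D^3\to(0,\infty)$ is any function with the following two properties. It is symmetric in its arguments, and for each $b,c\in\D$ there are numbers $\lambda_0\ge\lambda_1\ge\dots\ge0$, depending on $(b,c)$, such that
\begin{equation}\label{e:trace}
\cZ(a,b,c)=\sum_{i\ge0}\lambda_i^a\qquad\text{for all }a\in\D\;.
\end{equation}
We define
\[
\fs(a;b,c)=\log\frac{\cZ(a,b,c)^2}{\cZ(2a,b,c)}\ge0\;,\qquad\eta(a;b,c)=\sum_{i\ge1}\Bigl(\frac{\lambda_i}{\lambda_0}\Bigr)^a\;.
\]
The first quantity is the second R\'enyi entropy of the weights $\lambda_i^a$. The second is the total weight of the excited states. It makes sense for all real $a\ge1$ and is non-increasing in $a$.

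\begin{theorem}[Finite-size criterion]\label{t:doubling}
Suppose that $\fs(\ell;4\ell,4\ell)\le\frac19e^{-\mu\ell}$ for some $\ell\in\D$ and $\mu>0$. Then for every $L\in\D$ with $L\ge4\ell$ and all $b,c\in\{L,2L\}$,
\begin{equation}\label{e:eta}
\eta(L/2;b,c)\le\tfrac29e^{-\mu L/2}\;,\qquad\text{and hence}\qquad\lambda_1\le e^{-\mu}\lambda_0\;.
\end{equation}
Furthermore,
\begin{equation}\label{e:super}
\log\cZ(2L,2L,2L)\ge8\log\cZ(L,L,L)-1\;.
\end{equation}
\end{theorem}

The proof compares two effects. Doubling the length $a$ squares the entropy, while doubling a transverse side only multiplies it by a constant.

\begin{lemma}\label{l:square}
If $x=\fs(a;b,c)\le\frac19$, then $\eta(a;b,c)\le2x$ and $\fs(2a;b,c)\le x^2$.
\end{lemma}

\begin{proof}
Let $w_i=\lambda_i^a/\cZ(a,b,c)$ and $P=\sum w_i^2=e^{-x}$. Since $w_0\ge P$, we have $\eta=w_0^{-1}-1\le e^x-1\le1.1\,x$. Next,
\[
1-e^{-\fs(2a;b,c)}=\frac2{P^2}\sum_{i<j}w_i^2w_j^2\le\frac2{P^2}\Bigl(\sum_{i<j}w_iw_j\Bigr)^2=\frac{(e^x-1)^2}2\le0.61\,x^2\;,
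\]
which implies the second bound.
\end{proof}

\begin{lemma}\label{l:widen}
If $\fs(a;2a,c)\le\frac19$, then $\fs(a;4a,c)\le3\,\fs(a;2a,c)$.
\end{lemma}

\begin{proof}
One can pass from $\cZ(a,b,c)$ to $\cZ(2a,2b,c)$ by doubling the two sides in either order. By the symmetry of $\cZ$, this gives the identity
\[
\fs(a;2b,c)+2\,\fs(b;a,c)=\fs(b;2a,c)+2\,\fs(a;b,c)\;.
\]
Take $b=2a$ and drop the second term, which is non-negative. By Lemma~\ref{l:square}, $\fs(2a;2a,c)\le\fs(a;2a,c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:doubling}]
Suppose that $x=\fs(L/4;L,L)\le\frac19e^{-\mu L/4}$, as is the case for $L=4\ell$. Lemma~\ref{l:square} gives $\fs(L/2;L,L)\le x^2$. Two applications of Lemma~\ref{l:widen} with $a=L/2$ then give
\[
\fs(L/2;b,c)\le9x^2\le\tfrac19e^{-\mu L/2}\;,\qquad b,c\in\{L,2L\}\;.
\]
The case $b=c=2L$ is our supposition with $2L$ in place of $L$. By induction the bound holds for all $L\ge4\ell$, and \eqref{e:eta} follows from Lemma~\ref{l:square}. Finally, $8\log\cZ(L,L,L)-\log\cZ(2L,2L,2L)$ equals $4\fs(L;L,L)+2\fs(L;2L,L)+\fs(L;2L,2L)$, which is at most $\frac79$.
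\end{proof}

\section{Mass gap for the $\Phi^4_3$ measure}\label{s:gap}

We first put our partition functions into the form \eqref{e:trace}. Let the sides of $\Lambda$ be $(a,b,c)$ and fix $(\theta_2,\theta_3)$. For a configuration $\varphi$ on a plane $\{x_1=\text{const}\}$, let $\mathcal V(\varphi)$ be the part of $\cA$ involving only that plane. The transfer operator $\sT_{\theta_2\theta_3}$ acts on $L^2(d\varphi)$ with kernel
\[
\exp\Bigl(-\frac12\mathcal V(\varphi)-\frac\delta2\sum_x\bigl(\varphi(x)-\varphi'(x)\bigr)^2-\frac12\mathcal V(\varphi')\Bigr)\;.
\]
It is positive definite and of trace class, and it commutes with the flip $\varphi\mapsto-\varphi$. By the Perron--Frobenius theorem, its top eigenfunction is strictly positive and even. The partition function $\cZ_\theta$ is the trace of $\sT_{\theta_2\theta_3}^{a/\delta}$, with the flip inserted if $\theta_1=-$.

The criterion cannot apply to $\cZ_+$, whose entropy is close to $\log2$ because of the two phases. Instead, let $\hat\sT$ be the direct sum of the four operators $\sT_{\theta_2\theta_3}$, each restricted to even functions. Then
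\begin{equation}\label{e:hatZ}
\hat\cZ(a,b,c):=\frac12\sum_{\theta\in\{\pm\}^3}\cZ_\theta=\Tr\hat\sT^{a/\delta}\;.
\end{equation}
The middle expression is symmetric in $(a,b,c)$. So Section~\ref{s:doubling} applies to $\hat\cZ$, with $\lambda_i$ the eigenvalues of $\hat\sT^{1/\delta}$. Letting $a\to\infty$ in \eqref{e:griffiths} shows that $\lambda_0$ is attained in the block $\sT_{++}$.

Let $H_L=-\delta^{-1}\log\sT_{++}$ be the Hamiltonian with periodic cross-section $L\times L$, acting on all of $L^2(d\varphi)$. Denote its eigenvalues by $E_0<E_1\le E_2\le\dots$

\begin{theorem}\label{t:lattice}
For every $\mu\in(0,\sqrt2)$ there are $\eps_0,\delta_0,L_0>0$ such that for all $\eps\le\eps_0$ and all dyadic $\delta\le\delta_0$ and $L\ge L_0$,
\begin{equation}\label{e:spectrum}
E_1-E_0\le e^{-\mu L/2}\;,\qquad E_2-E_0\ge\mu\;.
\end{equation}
Moreover, if $|F|\le1$ and $F$ depends only on the field in a cube of side $L/2$, then for all dyadic $L'\ge L$,
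\begin{equation}\label{e:TV}
|\nu_{\eps,\delta,L'}(F)-\nu_{\eps,\delta,L}(F)|\le8e^{-\mu L/2}\;.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Verification of the criterion.} On any fixed torus, Theorem~\ref{t:torus} and the flip symmetry give $\cZ_+=2\cN(1+O(\eps^{1/6}))$, while the other seven terms in \eqref{e:hatZ} are exponentially smaller. Hence $\hat\cZ=\cN(1+O(\eps^{1/6}))$. We apply this to the tori $(\ell,4\ell,4\ell)$ and $(2\ell,4\ell,4\ell)$. The factors $e^{\fe|\Lambda|}$ cancel in $\fs$, which leaves the entropy of the free field. We compute it using $\prod_{j=1}^n(2\cosh w-2\cos\frac{2\pi j}n)=4\sinh^2\frac{nw}2$ and find
\[
\fs(\ell;4\ell,4\ell)=\sum_k\log\coth\frac{\ell\omega_k}2+O_\ell(\eps^{1/6})\;.
\]
Here $k$ ranges over $(\frac{\pi}{2\ell}\Z)^2\cap(-\frac\pi\delta,\frac\pi\delta]^2$, and $\omega_k>0$ is given by
\[
4\sinh^2\frac{\delta\omega_k}2=2\delta^2+4\sum_i\sin^2\frac{\delta k_i}2\;.
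\]
We have $\omega_k\gtrsim1+|k|$ and $\omega_k\to\sqrt{2+|k|^2}$ as $\delta\to0$. By dominated convergence the sum tends to a limit, which is at most $C\ell^2e^{-\sqrt2\ell}$ with $C$ universal. Choose $\ell$ so large that this is less than $\frac19e^{-\mu\ell}$ and that $e^{-\mu\ell}\le\frac12$. Then choose $\eps_0$ and $\delta_0$ small enough for Theorem~\ref{t:doubling} to apply, and put $L_0=4\ell$.

\emph{The spectrum.} By \eqref{e:eta}, all even eigenvalues of $H_L$ other than $E_0$ are at least $E_0+\mu$. Let $y_0\ge y_1\ge\dots$ be the eigenvalues of $e^{-L(H_L-E_0)/2}$ on odd functions, and let $\eta=\eta(L/2;L,L)$. The even trace minus the odd trace is $\cZ_{(-,+,+)}$, which is positive. So $\sum y_i\le1+\eta$.

On the cube of side $L$ we have $\cZ_{(-,+,+)}=\cZ_{(+,-,+)}$. The latter is at most twice the even trace of $\sT_{-+}^{L/\delta}$, and therefore at most $2\eta^2e^{-LE_0}$. Hence $\sum y_i^2\ge1-2\eta^2$, and
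\[
y_0\ge\frac{1-2\eta^2}{1+\eta}\ge1-2\eta\;,\qquad y_1\le3\eta\;.
\]
Since $\eta\le\frac29e^{-\mu L/2}$ and $L\ge4$, this proves \eqref{e:spectrum}.

\emph{Comparison of volumes.} Let $\hat\nu_{a,b,c}$ be the mixture of the eight Gibbs measures on the spaces $\cH_\theta$, with weights proportional to $\cZ_\theta$. Let $\Omega$ be the normalised top eigenfunction of $\sT_{++}$. Let $\pi_{b,c}$ be the law of the stationary reversible Markov chain of planes with transition kernel $\lambda_0^{-\delta}\Omega(\varphi)^{-1}\sT_{++}(\varphi,\varphi')\Omega(\varphi')$.

All of these measures are invariant under the flip, so we may assume that $F$ is even. If $F$ depends on a cube of side $r\le a-1$, then $\hat\nu_{a,b,c}(F)=\Tr(\mathsf S_F\hat\sT^{(a-r)/\delta})/\hat\cZ$. Here $\mathsf S_F$ is obtained by inserting $F$ into a product of $r/\delta$ transfer kernels. These kernels are positive, so $\|\mathsf S_F\|\le\lambda_0^r$. Also $\scal{\Omega,\mathsf S_F\Omega}=\lambda_0^r\pi_{b,c}(F)$. Therefore
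\begin{equation}\label{e:chain}
|\hat\nu_{a,b,c}(F)-\pi_{b,c}(F)|\le2\eta(a-r;b,c)\;.
\end{equation}
We pass from the cube of side $L$ to the cube of side $2L$ by doubling one side at a time. By \eqref{e:chain} and \eqref{e:eta}, each of the three steps changes $\hat\nu(F)$ by at most $\frac89e^{-\mu L/2}$. Summing over scales, the total change between $L$ and $L'$ is at most $\frac{16}3e^{-\mu L/2}$.

Under $\hat\nu_{L,L,L}$, the event $(\theta_2,\theta_3)\ne(+,+)$ has probability at most $\eta$, and by symmetry so does the event $(\theta_1,\theta_3)\ne(+,+)$. Thus
\begin{equation}\label{e:untwist}
|\hat\nu_{L,L,L}(F)-\nu_{\eps,\delta,L}(F)|\le4\eta\le\tfrac89e^{-\mu L/2}\;.
\end{equation}
Using this for both $L$ and $L'$ gives \eqref{e:TV}.
\end{proof}

We now remove both cut-offs. We identify a lattice field with the distribution $u(f)=\int_\LL uf$, where $f\in C^\infty_c(\R^3)$. A \emph{limit state} at temperature $\eps$ is a weak limit on $H^{-3}_{\rm loc}(\R^3)$ of measures $\nu_{\eps,\delta_n,L_n}$ with dyadic $\delta_n\to0$ and $L_n\to\infty$. No relation between $\delta_n$ and $L_n$ is imposed.

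Let $\Theta$ be the reflection in $\{x_1=0\}$, and let $F_r$ denote the translate of an observable $F$ by $re_1$. Recall from \cite[Ch.~6]{GJ} that a translation invariant, reflection positive measure $\nu$ has an Osterwalder--Schrader Hamiltonian $H\ge0$. It is characterised by $(F,e^{-rH}F')=\nu(\Theta F\cdot F'_r)$ for observables $F,F'$ in the half-space $\{x_1>0\}$. The \emph{mass} of $\nu$ is the bottom of the spectrum of $H$ on the orthogonal complement of the constants. A positive mass thus means a unique ground state with a gap above it.

\begin{theorem}\label{t:main}
Let $\mu\in(0,\sqrt2)$. For all sufficiently small $\eps$, limit states exist, and each of them has the form $\nu=\frac12(\nu^++\nu^-)$, where $\nu^-$ is the image of $\nu^+$ under $u\mapsto-u$ and:
\begin{enumerate}
\item The measure $\nu^+$ is translation invariant and reflection positive, and $\nu^+(u(f))=u_*\int f$ for some $u_*>0$.
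\item Let $i\in\{1,2,3\}$ and $r>0$. If $F_1,F_2\in L^2(\nu^+)$ depend only on the field in $\{x_i<0\}$ and in $\{x_i>r\}$ respectively, then
\begin{equation}\label{e:mixing}
|\Cov_{\nu^+}(F_1,F_2)|\le e^{-\mu r}\sqrt{\Var_{\nu^+}F_1\,\Var_{\nu^+}F_2}\;.
\end{equation}
In particular $\nu^+$ is ergodic, and its mass $m_\eps$ is at least $\mu$.
\end{enumerate}
As $\eps\to0$, for any choice of limit states,
\[
u_*\to1\;,\qquad m_\eps\to\sqrt2\;,
\]
and the finite dimensional distributions of $\eps^{-1/2}(u-1)$ under $\nu^+$ converge to those of the free field with covariance $(2-\Delta)^{-1}$.
\end{theorem}

\begin{proof}
\emph{Step 1: tightness.} The infrared bound \cite{FSS} states that $\nu_{\eps,\delta,L}(\scal{f,u}^2)\le\eps\scal{f,(-\Delta)^{-1}f}$ for periodic $f$ with mean zero. We split the Fourier sum at $|k|=\kappa$. For every $f$ supported in one period and every $\kappa>0$, this gives
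\begin{equation}\label{e:IR}
\nu_{\eps,\delta,L}\Bigl(\Bigl|u(f)-\bar u\int f\Bigr|^2\Bigr)\le C\eps\bigl(\kappa\|f\|_{L^1}^2+\kappa^{-2}\|f\|_{L^2}^2\bigr)\;,
\end{equation}
with $C$ universal. Testing with localised plane waves shows that $u-\bar u$ has bounded second moments in $H^{-2}_{\rm loc}$. It is therefore tight in $H^{-3}_{\rm loc}$.

To control $\bar u$, let $\cZ'_L$ be the periodic partition function on the cube of side $L$ with the extra factor $e^{\int\phi}$. It is again the trace of a power of a positive operator in each direction, so $\cZ'_{2L}\le(\cZ'_L)^8$. On the other hand, \eqref{e:super} gives $L^{-3}\log\hat\cZ_L\ge L_0^{-3}(\log\hat\cZ_{L_0}-1)$, and $\cZ_+\ge\hat\cZ/4$ by \eqref{e:griffiths}. By Theorem~\ref{t:torus} with $f=\pm1$, the ratio $\cZ'_{L_0}/\hat\cZ_{L_0}$ is bounded uniformly in $\delta$. Hence $\nu_{\eps,\delta,L}(e^{L^3\bar\phi})\le4e^{C_\eps L^3}$. By Chebyshev's inequality and symmetry, $\bar u$ is tight. So limit states exist.

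Let $\nu$ be one of them. It inherits reflection positivity and invariance under the flip and the lattice symmetries. It is invariant under dyadic translations, and by continuity under all translations.

\emph{Step 2: even observables.} On even functions with mean zero, $n$ steps of the chain $\pi_{L,L}$ contract the $L^2$ norm by $e^{-\mu n\delta}$, by \eqref{e:eta}. The conditional expectation of an even observable given a plane is even. By the Markov property, \eqref{e:mixing} therefore holds for $\pi_{L,L}$, $i=1$ and even $F_1,F_2$.

By \eqref{e:chain} and \eqref{e:untwist}, it also holds for $\nu$ when $F_1,F_2$ are even, bounded and continuous functions of finitely many $u(f)$. By density and symmetry, \eqref{e:mixing} holds for $\nu$, for each $i$, and for all even $F_1,F_2\in L^2(\nu)$ in the two half-spaces.

\emph{Step 3: the magnetisation.} Along a subsequence, $(u,\bar u)$ converges in law to a pair $(u,\fm)$. By Fatou's lemma, \eqref{e:IR} holds in the limit with $\fm$ in place of $\bar u$. Fix a test function $f_0$ with $\int f_0=1$, and let $f_R$ be any translate of $R^{-3}f_0(\cdot/R)$. Taking $\kappa=1/R$ gives
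\begin{equation}\label{e:m}
\E|u(f_R)-\fm|^2\le C\eps/R\;.
\end{equation}
So, up to null sets, $\fm$ is an odd function of the field in any given half-space, and it is invariant under translations and reflections. Applying Step 2 with $F_1=F_2$ a bounded function of $|\fm|$ shows that $|\fm|$ is almost surely equal to a constant $u_*$.

\emph{Step 4: small $\eps$.} Let $f_0$ be as above, let $f_1,\dots,f_k$ be further test functions, and let $\chi\in C_c(\R^{k+1})$. Put
\[
F=\chi\bigl(X(f_0),\dots,X(f_k)\bigr)\;,\qquad X=\eps^{-1/2}(u-1)\;.
\]
Fix $L$ and let $\eps,\delta\to0$. By Theorem~\ref{t:torus}, the Laplace transforms of $X$ conditioned on $\bar u>0$ converge to those of the free field on the torus. Conditioned on $\bar u<0$, we have $u(f_0)\to-1$ in probability, so that $F$ vanishes with probability tending to one.

By \eqref{e:TV}, replacing the torus by a limit state changes the expectation of $F$ by at most $8e^{-\mu L/2}\sup|\chi|$. Letting $L\to\infty$ afterwards, we obtain
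\begin{equation}\label{e:clt}
\lim_{\eps\to0}\nu(F)=\tfrac12\E_{\rm free}(F)
\end{equation}
for any choice of limit states, where on the right $X$ is the free field on $\R^3$. By the flip symmetry, $|u(f_0)|\to1$ in probability. Then \eqref{e:m} with $R=1$ gives $u_*\to1$. In particular, for small $\eps$ all limit states have $u_*>0$, and we can define
\[
\nu^\pm=\nu(\,\cdot\mid\fm=\pm u_*)\;.
\]
By \eqref{e:m} we have $\nu^-(F)\to0$. Hence \eqref{e:clt} gives the convergence to the free field under $\nu^+$.

\emph{Step 5: the pure phases.} The measure $\nu^+$ is translation invariant, and \eqref{e:m} identifies its mean. For an observable $F$ put $\tilde F(u)=F(\sgn(\fm)u)$. Then $\tilde F$ is even, and the law of $\sgn(\fm)u$ under $\nu$ is $\nu^+$. By Step 3, $\tilde F$ depends on the same half-space as $F$. So \eqref{e:mixing} follows from Step 2, and reflection positivity from $\nu^+(\Theta F\cdot F)=\nu(\Theta\tilde F\cdot\tilde F)$.

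By the spectral theorem, $m_\eps\ge m$ holds if and only if
\begin{equation}\label{e:char}
\Cov_{\nu^+}(\Theta F,F_r)\le e^{-mr}\Var_{\nu^+}F
\end{equation}
for all $r>0$ and all square integrable $F$ in $\{x_1>0\}$. Thus $m_\eps\ge\mu$. Since $\mu<\sqrt2$ was arbitrary, $\liminf_{\eps\to0}m_\eps\ge\sqrt2$.

Suppose finally that $m_\eps\ge m>\sqrt2$ along a sequence $\eps\to0$. By Step 4, \eqref{e:char} then holds for the free field and for bounded continuous functions $F$ of $X(f)$. By truncation it holds for $F=X(f)$. For $f\ge0$, $f\neq0$ and large $r$, this contradicts the formula $e^{-\sqrt2|x|}/(4\pi|x|)$ for the free covariance. Hence $m_\eps\to\sqrt2$.
\end{proof}

\begin{remark}
Since \eqref{e:TV} is uniform in $\delta$, the limits $\delta\to0$ and $L\to\infty$ can be exchanged. In particular, the limit state is unique as soon as the lattice measures converge on each fixed torus. We refer to \cite{HM,CGW} for convergence results of this kind, which we have not needed.
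\end{remark}

\begin{remark}
Our results concern small $\eps$. We expect a mass gap throughout the two-phase region, but we can only verify the hypothesis of Theorem~\ref{t:doubling} close to the Gaussian limit. We also do not address rotation invariance, or the question whether the bottom of the excited spectrum is an isolated mass shell.
\end{remark}

\end{document}
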